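\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,times}
\usepackage[margin=1in]{geometry}

\newcommand{\bits}{\{-1,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AND}{\operatorname{AND}}
\newcommand{\OR}{\operatorname{OR}}
\newcommand{\adv}{\operatorname{adv}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\odeg}{\widetilde{\operatorname{odeg}}}
\newcommand{\tdeg}{\deg_{\pm}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\title{Optimal Hardness Amplification for Approximate Degree\\ and the Complexity of DNF Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

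\begin{document}
\maketitle

\begin{abstract}
Bun and Thaler proved that if $f$ has one-sided approximate degree $D$, then polynomials of degree $\Omega(D)$ cannot approximate the OR of $N$ copies of $f$ to error $1-2^{-N}$. We strengthen this theorem in both the error and the degree. For the OR itself, we improve the error to $1-N^{-\Omega(N)}$. Replacing the OR by a monotone DNF of polynomial size, we obtain the same error at degree $\Omega(D\log N)$, together with threshold degree $\Omega(\min\{N,D\log N\})$. More generally, a monotone DNF of size $s$ multiplies the degree by $\Omega(\log s)$. No function of $N$ copies achieves a better error, and no monotone DNF of size $s$ achieves a larger gain in threshold degree, up to constants in the exponent and the degree.

Together with a new upper bound, this determines the tradeoff between degree and error for DNF formulas. For $n^{1/3}\log^{2/3}n\ll d\le n^{1/2-\Omega(1)}$, the best error of degree-$d$ polynomials on the hardest polynomial-size DNF is $1-\exp(-\Theta(n\log^3 n/d^2))$. The largest threshold degree of an $s$-term DNF is $\Theta(n^{1/3}\log^{2/3}s)$ for all $n\le s\le 2^n$. Finally, every polynomial-size DNF has a polynomial threshold function of degree $\tilde O(n^{1/3})$ and weight $\exp(\tilde O(n^{1/3}))$, which answers a question of Klivans and Servedio.
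\end{abstract}

\section{Introduction}

For a Boolean function $F:\bits^n\to\bits$, define the \emph{advantage} of degree $d$ by
\[
\adv_d(F)=1-\min_{\deg P\le d}\|P-F\|_\infty .
\]
The $\eps$-approximate degree of $F$ is the least $d$ with $\adv_d(F)\ge 1-\eps$. The \emph{threshold degree} $\tdeg(F)$ is the least $d$ with $\adv_d(F)>0$. Equivalently, it is the least degree of a polynomial that has the sign of $F$ everywhere. Functions with exponentially small advantage give lower bounds on discrepancy, threshold weight and the size of majority circuits. Functions with large advantage can be learned efficiently.

Bun and Thaler \cite{BT} found a generic way to make the advantage small. They start from a function $f$ that is hard to approximate in a one-sided sense, and show that the OR of $N$ disjoint copies of $f$ has advantage below $2^{-N}$. The OR costs only one layer of gates, and their theorem began a line of work that led to near-optimal lower bounds for AC$^0$ \cite{She14,SW}.

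The theorem leaves two questions. Is a constant factor per copy the true rate at which the advantage falls? And can the \emph{degree} be amplified along with the error, with no further copies or layers? We answer both. The true rate is a polynomial factor per copy. The degree can be multiplied by the logarithm of the size of the combining formula, and by no more.

To prove the last assertion we construct new approximating polynomials for arbitrary DNF formulas. They match the lower bounds given by our amplification theorem. In particular, we close the gap between the $\Omega(n^{1/3})$ lower bound of Minsky and Papert \cite{MP} and the $O(n^{1/3}\log n)$ upper bound of Klivans and Servedio \cite{KS} on the threshold degree of polynomial-size DNFs.

\section{Overview of Results and Techniques}

\subsection{Hardness Amplification}

We write $-1$ for true and $1$ for false. The \emph{one-sided approximate degree} $\odeg(f)$ is the least degree of a polynomial $p$ with $|p-1|\le 1/3$ on $f^{-1}(1)$ and $p\le -2/3$ on $f^{-1}(-1)$. We write $H\circ f$ for $H(f,\dots,f)$ on disjoint blocks of variables, and call $H$ the \emph{combiner}. The size of a DNF is its number of terms.

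\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. For all integers $t,\ell\ge1$, with $N=t\ell$, there is a monotone DNF $H_{t,\ell}$ on $2N$ variables, of size at most $t2^{\ell}$, such that the following holds. Let $f$ be any nonconstant Boolean function, let $D=\odeg(f)$, and let $d\le c\ell D$. Then
\[
\adv_d(H_{t,\ell}\circ f)\le\Big(\frac{d}{ND}\Big)^{N/80},
\qquad\text{and}\qquad
\adv_d(H_{t,\ell}\circ f)=0\ \text{ if } d<N/40 .
\]
In particular, $\tdeg(H_{t,\ell}\circ f)=\Omega(\min\{N,\ell D\})$. The function $H_{t,1}$ is the OR of $t$ of its variables.
\end{theorem}

The choices $\ell=1$ and $\ell=\lceil\log N\rceil$ give the two cases of most interest.

\begin{corollary}\label{cor:cases}
Let $N\ge2$, let $f$ be nonconstant, and let $D=\odeg(f)$.
\begin{enumerate}
\item[(a)] $\adv_d(\OR_N\circ f)\le N^{-N/80}$ for all $d\le cD$.
\item[(b)] There is a monotone DNF $H$ of size $O(N^2)$ on at most $2N$ variables, independent of $f$, such that $\adv_d(H\circ f)\le N^{-\Omega(N)}$ for all $d$ up to $\Omega(D\log N)$, and $\tdeg(H\circ f)=\Omega(\min\{N,D\log N\})$.
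\end{enumerate}
\end{corollary}

\noindent\textbf{Remark:} If the top gate of a circuit for $f$ is an AND, then the terms of $H_{t,\ell}$ merge into it. So $H_{t,\ell}\circ f$ has the same depth as $\OR_N\circ f$. For example, it is a DNF when $f$ is a conjunction, and has depth three when $f$ is a CNF.

\medskip
Section~\ref{sec:tight} shows that Theorem~\ref{thm:main} is tight, already when $f$ is an AND. No combiner on $2N$ variables gives threshold degree above $2N$. For $\ell\le N^{1-\Omega(1)}$ and $d\ge 2N$, no such combiner gives advantage below $(d/(ND))^{O(N)}$. No monotone DNF of size $s$ can replace the factor $\ell$ in the threshold degree bound by more than $O(\log s)$.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|c|c|c|}
\hline
Reference & Combiner & Degree & Advantage & Threshold degree\\
\hline
Bun and Thaler \cite{BT} & OR & $\Omega(D)$ & $2^{-N}$ & --\\
Sherstov \cite{She14} & OR & -- & -- & $\Omega(\min\{N,D\})$\\
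This work & OR & $\Omega(D)$ & $N^{-\Omega(N)}$ & $\Omega(\min\{N,D\})$\\
This work & DNF, size $O(N^2)$ & $\Omega(D\log N)$ & $N^{-\Omega(N)}$ & $\Omega(\min\{N,D\log N\})$\\
This work & DNF, size $N2^\ell$ & $\Omega(\ell D)$ & $(2N/\ell)^{-\Omega(N)}$ & $\Omega(\min\{N,\ell D\})$\\
\hline
\end{tabular}
\caption{Amplification with $\Theta(N)$ copies of an arbitrary function of one-sided approximate degree $D$. All the combiners are monotone.}
\end{table}

\paragraph{Prior Work on Hardness Amplification.}
The closest results are the theorem of Bun and Thaler and its strengthening to threshold degree by Sherstov \cite{She14}, both shown in the table. Thaler \cite{Tha} obtained advantage $2^{-N}$ with ODD-MAX-BIT as the combiner. Bouland et al.\ \cite{BCHTV} used a gapped majority to amplify two-sided approximate degree. Those amplification theorems keep the degree at $\Theta(D)$. The XOR lemmas of O'Donnell and Servedio \cite{OS} and Sherstov \cite{She12} do amplify the degree. In particular, O'Donnell and Servedio used parities of $\log n$ bits to gain logarithmic factors in the threshold degree of AC$^0$, paying one layer of gates for each gain.

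\paragraph{Comparison to Prior Work.}
Theorem~\ref{thm:main} is a direct product theorem that interpolates between the OR ($\ell=1$) and a monotone analogue of the XOR lemma ($t=1$). It needs no extra layer because the combiner never negates a copy of $f$. The argument of \cite{BT} can also be made to give advantage $N^{-\Omega(N)}$, but only by giving up a factor $N^{\Omega(1)}$ in the degree. We give up a constant factor.

\paragraph{Proof Idea.}
We view a dual witness as a pair of distributions that low-degree polynomials cannot tell apart, as in \cite{BIVW}. For $f$, one distribution is always false and the other is true except with a small constant probability $\eps$. We call the exceptional event an \emph{erasure}.

The combiner is a secret sharing scheme based on a linear code. Each of $\ell$ shares is stored in a pair of copies of $f$, by choosing which of the two is true. A polynomial must spend degree $\Omega(D)$ to read one share, and it needs $\Omega(\ell)$ shares to learn anything. A monotone DNF can still recover the secret when a few shares are erased.

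The probability of too many erasures is $2^{-\Theta(N)}$, and this is the usual bound on the advantage. To go further, we refine the witness so that an erased copy \emph{itself} looks almost like a true copy to polynomials of degree $a\approx d/N$ (Lemma~\ref{lem:witness}). A monomial of degree $d$ can exceed degree $a$ on only a small fraction of the copies. So the polynomial depends on the number of erasures through a univariate polynomial of degree less than $N/40$. An extrapolation argument, in the spirit of the corrections in \cite{She14,BCHTV}, then removes the effect of erasures completely. Only the small error of the refined witness remains. We obtain that witness by multiplying a given one by the square of an extremal polynomial.

\subsection{Tight Bounds for DNF Formulas}

Beigel \cite{Bei} gave a DNF with advantage $\exp(-\Omega(n/d^2))$, and Bun and Thaler \cite{BT} obtained this bound for a read-once DNF. For decision lists, nearly matching polynomials are known \cite{KS06,PP}. For general DNFs, Klivans and Servedio \cite{KS} bounded the threshold degree, but the advantage guaranteed by their construction is only doubly exponentially small. We prove the following.

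\begin{theorem}\label{thm:upper}
Let $F$ be a DNF of size at most $s$ on $n$ variables, where $s\ge 2$, and let $1\le w\le n$ be an integer. Then
\[
\adv_d(F)\ge (sn)^{-O((n/w)\log s)}\qquad\text{for some}\qquad d=O\big(\sqrt{w\log s}+(n/w)\log s\big).
\]
\end{theorem}

Theorem~\ref{thm:main} supplies matching lower bounds.

\begin{corollary}\label{cor:degree}
For $n\le s\le 2^n$, the largest threshold degree of a DNF of size at most $s$ on $n$ variables is $\Theta(n^{1/3}\log^{2/3}s)$.
\end{corollary}

\begin{corollary}\label{cor:error}
Fix $A\ge1$ and $\zeta>0$. There is a constant $C$ such that, for all large $n$ and all $d$ with $Cn^{1/3}\log^{2/3}n\le d\le n^{1/2-\zeta}$, the minimum of $\adv_d(F)$ over DNFs $F$ of size at most $n^A$ on $n$ variables is
\[
\exp\big(-\Theta(n\log^3 n/d^2)\big).
\]
\end{corollary}

The new part of Corollary~\ref{cor:degree} is the lower bound. Its upper bound also follows by using the small-error polynomials of \cite{BCWZ} in the argument of \cite{KS}.

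\paragraph{Proof Idea.}
Following \cite{KS}, we handle narrow terms by approximating polynomials, and wide terms by branching on false literals. Klivans and Servedio use a decision tree for the branching, and their weights grow exponentially with its number of leaves. We branch on all useful literals at once. A literal is useful if it lowers the value of a game defined in the style of Littlestone's dimension \cite{Lit}. The weights then grow exponentially only in the value of the game, which is $O((n/w)\log s)$.

\subsection{Discussion}

For combiners of polynomial size, the gains over \cite{BT,She14} are a logarithmic factor in the degree and a logarithmic factor in the exponent of the advantage. Our upper bounds show that no larger gain exists. Two questions are left open. First, for DNFs of superpolynomial size we determine the threshold degree, but our two bounds on the advantage no longer match. Second, it is open whether a polynomial-size circuit of constant depth can have approximate degree or threshold degree $\Omega(n)$ \cite{BT17}. Bounds of $n^{1-\delta}$ are known \cite{BT17,SW,She22}. Their proofs go beyond block composition, and we do not improve their exponents.

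\subsection{Paper Roadmap}
Section~\ref{sec:prelim} collects the known facts that we use. Section~\ref{sec:amp} proves Theorem~\ref{thm:main}. Section~\ref{sec:dnf} proves the results on DNFs and the tightness of Theorem~\ref{thm:main}. Section~\ref{sec:apps} treats threshold weight and learning.

\section{Preliminaries}\label{sec:prelim}

Fix a nonconstant $f:\bits^m\to\bits$, and let $X_+=f^{-1}(1)$ be its set of false inputs. For real functions on $\bits^m$, let $\ip{\phi}{p}=\sum_x\phi(x)p(x)$ and $\|\phi\|_1=\sum_x|\phi(x)|$. We write $\phi=\phi^+-\phi^-$ for the decomposition into positive and negative parts. We write $\phi\equiv_d\phi'$ if $\ip{\phi}{p}=\ip{\phi'}{p}$ for every polynomial $p$ of degree at most $d$. Logarithms are base 2 unless written $\ln$.

\begin{fact}[\cite{BT}]\label{fact:dual}
If $\odeg(f)>d$, then there is a function $\psi$ with $\psi\equiv_d0$, $\|\psi\|_1=1$, $\ip{\psi}{f}>1/3$, and $\psi\le0$ on $f^{-1}(-1)$.
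\end{fact}

The next fact is the Hahn--Banach theorem, applied to the restrictions of polynomials to $X_+$.

\begin{fact}\label{fact:hb}
Suppose that $|\ip{\phi}{p}|\le K$ for every polynomial $p$ of degree at most $d$ with $|p|\le1$ on $X_+$. Then $\phi\equiv_d\sigma$ for some $\sigma$ supported on $X_+$ with $\|\sigma\|_1\le K$.
\end{fact}

\begin{fact}[\cite{NS,BT}]\label{fact:and}
$\odeg(\AND_m)=\Theta(\sqrt m)$.
\end{fact}

\begin{fact}[\cite{BCWZ}]\label{fact:small}
For $0<\eps\le1/3$, the $0/1$-valued conjunction of at most $w$ literals is approximated pointwise to error $\eps$ by a polynomial of degree $O(\sqrt{w\log(1/\eps)})$.
\end{fact}

The Chebyshev polynomial $T_a$ satisfies $|T_a|\le1$ on $[-1,1]$ and $T_a(1+z)\ge1+a^2z$ for $z\ge0$. If $F(x)P(x)\ge\delta$ and $|P(x)|\le M$ for all $x$, and $\deg P\le d$, then $P/M$ shows that $\adv_d(F)\ge\delta/M$.

\section{Hardness Amplification for Approximate Degree}\label{sec:amp}

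\subsection{A Refined Dual Witness}

In the following lemma, $\alpha$ represents a true copy of $f$, $\beta$ an erased copy, and $\mu$ a false copy.

\begin{lemma}\label{lem:witness}
For every $\eps\in(0,1/2)$ there is a $\kappa>0$ with the following property. Let $f$ be nonconstant, let $D=\odeg(f)$, and let $a$ be an integer with $0\le a\le\kappa D$. Then there are probability distributions $\alpha,\beta,\mu$, with $\beta$ and $\mu$ supported on $X_+$, such that
\begin{gather}
\alpha(X_+)\le\sqrt{a/(\kappa D)},\label{eq:true}\\
\alpha\equiv_a\beta,\label{eq:low}\\
(1-\eps)\alpha+\eps\beta\equiv_r\mu\quad\text{for every integer } 0\le r<\kappa D.\label{eq:high}
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda=\eps/2$. Fix an even integer $j\ge 2$ with $5^{1/j}\le1+\lambda$. Set $\kappa=1/(32j)$ and $D_1=\lfloor (D-1)/j\rfloor$, so that $D_1+1\ge D/j$.

\paragraph{Step 1: A witness with a small negative part.}
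Take $\psi$ from Fact~\ref{fact:dual} with $d=D-1$, and let $b$ be the mass of $-\psi$ on $f^{-1}(-1)$. Since $\psi$ sums to zero, $\ip{\psi}{f}=2b$, and hence $b>1/6$. Let $y_0$ be the restriction of $-\psi/b$ to $f^{-1}(-1)$, and let $\tau$ be the restriction of $\psi/b$ to $X_+$. Then $y_0$ is a probability distribution, $y_0\equiv_{D-1}\tau$, and $\|\tau\|_1=(1-b)/b<5$.

Let $p$ have degree at most $D_1$, with $|p|\le1$ on $X_+$. By Jensen's inequality,
\[
|\ip{y_0}{p}|^j\le\ip{y_0}{p^j}=\ip{\tau}{p^j}\le5 .
\]
Fact~\ref{fact:hb} now gives $\sigma_0\equiv_{D_1}y_0$, supported on $X_+$, with $\|\sigma_0\|_1\le1+\lambda$. The values of $\sigma_0$ sum to $1$, so $\|\sigma_0^-\|_1\le\lambda/2$. Define
\[
\omega=\sigma_0^++\sigma_0^-/\lambda .
\]
Then $\omega\ge\sigma_0$ and $\|\omega\|_1\le1+\lambda/2+1/2\le2$.

\paragraph{Step 2: Reweighting.}
For $0\le k\le D_1/2$, let
\[
R_k=\max\{\ip{y_0}{g^2}:\ \deg g\le k,\ \ip{\omega}{g^2}=1\}.
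\]
Every $g$ of degree at most $D_1/2$ satisfies $\ip{y_0}{g^2}=\ip{\sigma_0}{g^2}\le\ip{\omega}{g^2}$. So the first quadratic form vanishes on the null space of the last, the maximum is attained, and
\[
1/2\le R_0\le R_1\le\dots\le1 .
\]

We claim that there is a $k\ge0$ with $k+a\le D_1/4$ and
\begin{equation}\label{eq:gap}
\Delta:=R_{k+a}-R_k\le 8ja/D .
\end{equation}
If $a=0$, take $k=0$. If $a\ge1$, then $D/j\ge32a$. Hence $D_1\ge D/(2j)$, and $M=\lfloor D_1/(4a)\rfloor$ is at least $D/(16ja)$. One of the $M$ increments in the sequence $R_0,R_a,\dots,R_{Ma}$ is at most $1/(2M)$, which proves the claim.

Let $g$ attain $R_k$, and define
\[
\pi=g^2\omega,\qquad y=g^2y_0/R_k,\qquad\sigma=g^2\sigma_0/R_k .
\]
Here $\pi$ is a probability distribution on $X_+$, and $y$ is a probability distribution on $f^{-1}(-1)$. Since $\sigma_0^-\le\lambda\omega$ and $R_k\ge1/2$,
\begin{equation}\label{eq:sigma}
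\sigma\ge-\eps\pi\qquad\text{and}\qquad y\equiv_{D_1-2k}\sigma .
\end{equation}
Every integer $r\ge 0$ with $r<\kappa D\le(D_1+1)/32$ satisfies $r\le D_1/2\le D_1-2k$. So $y\equiv_r\sigma$ for these $r$.

\paragraph{Step 3: The distributions $y$ and $\pi$ are close in degree $a$.}
By the definition of $R_{k+a}$, the bilinear form
\[
B(h,h')=R_{k+a}\ip{\omega}{hh'}-\ip{y_0}{hh'}
\]
is positive semidefinite on polynomials of degree at most $k+a$. Moreover, $B(g,g)=\Delta$. Let $p$ have degree at most $a$, with $|p|\le1$ on $X_+$. Then $B(gp,gp)\le R_{k+a}\ip{\pi}{p^2}\le1$, and Cauchy--Schwarz gives
\[
\big|R_k\ip{\pi-y}{p}+\Delta\ip{\pi}{p}\big|=|B(g,gp)|\le\sqrt\Delta .
\]
Hence $|\ip{y-\pi}{p}|\le2(\sqrt\Delta+\Delta)\le4\sqrt\Delta$.

By Fact~\ref{fact:hb}, $y-\pi\equiv_ae$ for some $e$ supported on $X_+$ with $\|e\|_1\le4\sqrt\Delta$. The values of $e$ sum to zero, so $e^+$ and $e^-$ have the same mass $\eta$. By \eqref{eq:gap}, $\eta\le2\sqrt\Delta\le\sqrt{a/(\kappa D)}$. Set
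\[
\alpha=\frac{y+e^-}{1+\eta},\qquad
\beta=\frac{\pi+e^+}{1+\eta},\qquad
\mu=\frac{(1-\eps)(\sigma+e^-)+\eps(\pi+e^+)}{1+\eta}.
\]
Each has total mass $1$, and $\mu\ge0$ by \eqref{eq:sigma}. Property \eqref{eq:true} holds because $\alpha(X_+)\le\eta$, and \eqref{eq:low} restates $y-\pi\equiv_ae$. Property \eqref{eq:high} holds because $(1-\eps)\alpha+\eps\beta-\mu$ is a multiple of $y-\sigma$.
\end{proof}

\subsection{An Extrapolation Lemma}

From now on, $\eps=2^{-49}$, and $\kappa$ is the corresponding constant of Lemma~\ref{lem:witness}. We have not tried to optimize constants.

\begin{lemma}\label{lem:binomial}
Let $Q$ be a univariate polynomial of degree at most $N/40$, and suppose that $Q(k)\le\theta$ for all integers $0\le k\le N/20$. Let $K$ be binomially distributed with parameters $N$ and $\eps$. Then $\E\,Q(K)\le\theta$, and the inequality is strict if $Q(0)<\theta$.
\end{lemma}

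\begin{proof}
Subtracting a constant, assume that $\theta=0$. Let $J=\lfloor N/40\rfloor$ and $b(k)=\Pr[K=k]$. For an integer $k>N/20$, Lagrange interpolation gives $Q(k)=\sum_{i=0}^JQ(i)L_i(k)$, where
\[
|L_i(k)|=\binom ki\binom{k-i-1}{J-i}\le3^k .
\]
For $i\le J$ and such $k\le N$, we have $N<20k$ and $k-i\ge k/2$. Therefore
\[
\frac{b(k)}{b(i)}\le2^N(2\eps)^{k-i}\le2^{20k}\cdot2^{-24k}=16^{-k}.
\]
It follows that $\sum_{k>N/20}b(k)|L_i(k)|\le b(i)\sum_{k\ge1}(3/16)^k\le b(i)/2$. The values of $Q$ at the integers $0\le k\le N/20$ are nonpositive, so
\[
\E\,Q(K)\le\sum_{i=0}^Jb(i)Q(i)+\frac12\sum_{i=0}^Jb(i)|Q(i)|=\frac12\sum_{i=0}^Jb(i)Q(i).
\]
This proves both assertions.
\end{proof}

\subsection{The Combiner}

We use the standard Gilbert--Varshamov construction. A Hamming ball of radius $\ell/10$ in $\F_2^\ell$ has at most $2^{0.47\ell}$ points. So every subspace of dimension at most $\ell/2$ is at distance more than $\ell/10$ from some vector. Adding such vectors one at a time, we obtain a subspace of dimension $\lceil\ell/2\rceil$ whose nonzero vectors have weight more than $\ell/10$. Let $\cC$ be its dual, which has dimension $\lfloor\ell/2\rfloor$. Choose $z$ at distance more than $\ell/10$ from $\cC$. Then:
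\begin{enumerate}
\item[(C1)] Any set of at most $\ell/10$ coordinates of a uniformly random element of $\cC$ is uniformly distributed. The same holds for $\cC+z$.
\item[(C2)] Every element of $\cC$ differs from every element of $\cC+z$ in more than $\ell/10$ coordinates.
\end{enumerate}

The variables of $H_{t,\ell}$ are $v_{r,i,b}$ for $r\in[t]$, $i\in[\ell]$ and $b\in\F_2$. Define
\[
H_{t,\ell}=\bigvee_{r\in[t]}\ \bigvee_{u\in\cC+z}\ \bigvee_{\substack{I\subseteq[\ell]\\|I|\ge9\ell/10}}\ \bigwedge_{i\in I}v_{r,i,u_i}.
\]
This DNF has at most $t\cdot2^{\ell/2}\cdot2^{0.47\ell}\le t2^\ell$ terms, and it can be constructed in time $\operatorname{poly}(t,2^\ell)$. For $\ell=1$ we have $\cC=\{0\}$ and $z=1$, so $H_{t,1}=\bigvee_rv_{r,1,1}$.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $c=(\kappa/(40\cdot4^{40}))^2$ and $F=H_{t,\ell}\circ f$. Fix $d\le c\ell D$, and suppose that $\delta=\adv_d(F)$ is positive. An optimal polynomial $P$ of degree at most $d$ satisfies
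\begin{equation}\label{eq:P}
\delta\le P(x)\le2\ \text{ if $F(x)$ is false},\qquad P(x)<0\ \text{ if $F(x)$ is true}.
\end{equation}
Set $a=\lfloor40d/N\rfloor$. Then $a\le40cD\le\kappa D$ and $d/(a+1)<N/40$. Take $\alpha,\beta,\mu$ from Lemma~\ref{lem:witness}.

For $b\in\F_2$, we define a distribution $\mathcal D_b$ on the inputs of $F$. Choose $u^1,\dots,u^t$ independently and uniformly from $\cC+bz$. Call the $N$ blocks indexed by $(r,i,u^r_i)$ \emph{active}, and the other $N$ blocks \emph{idle}. Draw all blocks independently: the active ones from $(1-\eps)\alpha+\eps\beta$, and the idle ones from $\mu$. Let $E_b$ be the expectation of $P$ under $\mathcal D_b$.

\begin{claim}\label{cl:equal}
$\delta\le E_0=E_1$.
\end{claim}

\begin{proof}
Idle blocks are always false. So under $\mathcal D_0$, a term with indices $(r,u,I)$ can be satisfied only if $u\in\cC+z$ agrees with $u^r\in\cC$ on $I$. This is impossible by (C2). Hence $F$ is always false under $\mathcal D_0$, and $E_0\ge\delta$.

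Now fix a monomial of degree at most $d\le\kappa\ell D/10$. It has degree at least $\kappa D$ in at most $\ell/10$ blocks. Given $u^1,\dots,u^t$, its expectation is a product with one factor for each block. By \eqref{eq:high}, the factor of a block in which the degree is below $\kappa D$ does not depend on whether that block is active. So the product depends on a fixed set of at most $\ell/10$ of the bits $u^r_i$. By (C1), these bits have the same distribution for $b=0$ and $b=1$.
\end{proof}

For $0\le k\le N$, let $Q(k)$ be the expectation of $P$ in the following variant of $\mathcal D_1$. A uniformly random set $S$ of exactly $k$ active blocks is drawn from $\beta$, and the other active blocks are drawn from $\alpha$. Then $E_1=\E\,Q(K)$, with $K$ as in Lemma~\ref{lem:binomial}.

\begin{claim}\label{cl:degree}
On $\{0,\dots,N\}$, the function $Q$ agrees with a polynomial of degree less than $N/40$.
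\end{claim}

\begin{proof}
Fix $u^1,\dots,u^t$ and a monomial of degree at most $d$. Let $\chi_B$ be its part in block $B$. Given $S$, an active block $B$ contributes the factor
\[
\ip{\alpha}{\chi_B}+\mathbf 1[B\in S]\,\ip{\beta-\alpha}{\chi_B}
\]
to the expectation of the monomial. By \eqref{eq:low}, the second coefficient vanishes unless $\deg\chi_B\ge a+1$, which happens for at most $d/(a+1)<N/40$ blocks. The average over $S$ of a product of $i$ distinct indicators is $\binom ki/\binom Ni$, a polynomial of degree $i$ in $k$.
\end{proof}

Let $k\le N/20$. If at most $N/10$ active blocks are false, then for some $r$ at most $\ell/10$ of the active blocks $(r,i,u^r_i)$ are false, and so $F$ is true. Thus $F$ can be false only if more than $N/20$ of the blocks drawn from $\alpha$ are false. This has probability at most $2^N\alpha(X_+)^{N/20}$.

Suppose first that $d<N/40$. Then $a=0$, so $\alpha(X_+)=0$ by \eqref{eq:true}, and $Q(k)<0$ for every $k\le N/20$. Lemma~\ref{lem:binomial} gives $E_1<0$, contradicting Claim~\ref{cl:equal}. Hence $\adv_d(F)=0$ in this case.

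In general, let $\rho=d/(ND)$, so that $\rho\le c$. By \eqref{eq:true}, $\alpha(X_+)\le\sqrt{40\rho/\kappa}$. By \eqref{eq:P}, every $k\le N/20$ then satisfies
\[
Q(k)\le2^{N+1}(40\rho/\kappa)^{N/40}\le\big(40\cdot4^{40}\rho/\kappa\big)^{N/40}\le\rho^{N/80}.
\]
Claims~\ref{cl:equal} and~\ref{cl:degree} and Lemma~\ref{lem:binomial} give $\delta\le E_1\le\rho^{N/80}$. \qed

\section{Tight Bounds for DNF Formulas}\label{sec:dnf}

\subsection{The Rank of a Family of Terms}

Fix $w$. We regard a term as a subset of the $2n$ literals. For a family $\cT$ of terms and a literal $v$, let $\cT_v=\{T\in\cT:v\notin T\}$. These are the terms that can still be satisfied when $v$ is false. Define recursively
\[
\rk(\cT)=\max_{T\in\cT}\ \max_{V\subseteq T,\ |V|=w}\Big(1+\min_{v\in V}\rk(\cT_v)\Big),
\]
with $\rk(\cT)=0$ if no term of $\cT$ has at least $w$ literals. The recursion terminates because $T\notin\cT_v$ for $v\in T$.

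Call a literal $v$ \emph{heavy} for $\cT$ if $\rk(\cT_v)<\rk(\cT)$, and \emph{light} otherwise. Every $T\in\cT$ has fewer than $w$ light literals, since a set $V$ of $w$ of them would give $\rk(\cT)\ge1+\rk(\cT)$.

\begin{lemma}\label{lem:rank}
If $|\cT|\le s$, then $\rk(\cT)\le(4n/w)(\ln s+1/2)$.
\end{lemma}

\begin{proof}
Let $R=\rk(\cT)\ge1$ and $\cT^0=\cT$. For $i=1,\dots,R$, choose $V_i\subseteq T_i\in\cT^{i-1}$ attaining the maximum in the definition of $\rk(\cT^{i-1})$. Then pick $v_i\in V_i$ uniformly at random, and let $\cT^i=(\cT^{i-1})_{v_i}$. The rank falls by at most one in each round, so all $R$ rounds can be played. Define
\[
\Phi_i=\sum_{T\in\cT^i}\exp\Big(\frac1w\sum_{k\le i}|T\cap V_k|\Big).
\]
In round $i$, a term $T$ survives with probability $1-q$, where $q=|T\cap V_i|/w$, and its weight is multiplied by $e^q$. Since $(1-q)e^q\le1$, we have $\E\,\Phi_i\le\Phi_0\le s$.

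Because $V_i\subseteq T_i\in\cT^{i-1}$, we have $\frac1w\sum_{k<i}|V_i\cap V_k|\le\ln\Phi_{i-1}$. Summing over $i$ and using Jensen's inequality,
\[
\E\Big[\frac1w\sum_{1\le k<i\le R}|V_i\cap V_k|\Big]\le R\ln s .
\]
On the other hand, let $n_v$ be the number of sets $V_i$ that contain the literal $v$. The $2n$ numbers $n_v$ sum to $Rw$, so always
\[
\sum_{1\le k<i\le R}|V_i\cap V_k|=\sum_v\binom{n_v}2\ge\frac{(Rw)^2}{4n}-\frac{Rw}2 .
\]
Hence $Rw/(4n)-1/2\le\ln s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

For a family $\cT$ of at most $s$ terms, let $F_\cT$ be their disjunction. For $T\in\cT$, let $p_{\cT,T}$ approximate, to error $1/(8s)$, the $0/1$-valued conjunction of the literals of $T$ that are light for $\cT$. By Fact~\ref{fact:small}, it can be chosen of degree $O(\sqrt{w\log s})$. Let $\xi_v$ be the degree-one polynomial that equals $1$ when $v$ is false and $0$ otherwise. Define recursively
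\[
P_\cT=\Big(1-2\sum_{T\in\cT}p_{\cT,T}\Big)+10s\sum_{v\text{ heavy for }\cT}\xi_v\,P_{\cT_v}.
\]
Its degree is at most $\rk(\cT)+O(\sqrt{w\log s})$. The expression in parentheses has absolute value at most $2s+5/4\le4s$. We show by induction on the rank that, for every $x$,
\begin{equation}\label{eq:induct}
F_\cT(x)P_\cT(x)\ge1/2\qquad\text{and}\qquad|P_\cT(x)|\le(14sn)^{\rk(\cT)+1}.
\end{equation}

Suppose that no heavy literal is false at $x$, as is always the case at rank zero. Then the second sum vanishes, and a term is true exactly when its light literals are. So $P_\cT(x)\ge3/4$ if $F_\cT(x)$ is false, and $P_\cT(x)\le-3/4$ if it is true.

Suppose instead that some heavy literal is false at $x$. Every such literal $v$ satisfies $F_{\cT_v}(x)=F_\cT(x)$. By induction, each contributes at least $5s$ to $F_\cT(x)P_\cT(x)$. Hence $F_\cT(x)P_\cT(x)\ge5s-4s\ge1/2$.

At most $n$ literals are false at $x$, so in both cases $|P_\cT(x)|\le4s+10sn(14sn)^{\rk(\cT)}\le(14sn)^{\rk(\cT)+1}$. This proves \eqref{eq:induct}, and the theorem follows from Lemma~\ref{lem:rank}. \qed

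\subsection{Matching Lower Bounds}

The function $H_{t,\ell}\circ\AND_m$ is a DNF of size at most $t2^\ell$ on $2t\ell m$ variables. We add dummy variables when this number is less than $n$.

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
The upper bound is Theorem~\ref{thm:upper} with $w=\lceil n^{2/3}\log^{1/3}s\rceil$. This part needs only $2\le s\le2^n$.

For the lower bound, assume that $n\ge4$. Let $\ell=\lfloor(\log s)/2\rfloor$, $t=\lfloor(n/(2\ell))^{1/3}\rfloor\ge1$ and $m=t^2$. Then $2t\ell m\le n$ and $t2^\ell\le n^{1/3}\sqrt s\le s$. By Fact~\ref{fact:and}, $\odeg(\AND_m)=\Theta(t)$. Theorem~\ref{thm:main} gives threshold degree $\Omega(t\ell)=\Omega(n^{1/3}\log^{2/3}s)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:error}]
Apply Theorem~\ref{thm:upper} with $s=n^A$ and $w=\lfloor c_1d^2/\log n\rfloor$, for a small constant $c_1$. If $C$ is large enough, the resulting degree is at most $d$. The advantage is at least $\exp(-O(n\log^3n/d^2))$.

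Conversely, let $\ell=\lfloor(\log n)/2\rfloor$. By Fact~\ref{fact:and}, we can choose $m=\Theta(d^2/\ell^2)$ so that $D=\odeg(\AND_m)$ satisfies $d\le c\ell D$. Let $t=\lfloor n/(2\ell m)\rfloor=\Theta(n\log n/d^2)$, which lies between $\Omega(n^{2\zeta})$ and $O(n^{1/3})$. For large $n$, the DNF $H_{t,\ell}\circ\AND_m$ has size at most $n$. We have $N=t\ell=\Theta(n\log^2n/d^2)$ and $d/(ND)\le1/t$. So Theorem~\ref{thm:main} bounds the advantage by $t^{-N/80}=\exp(-\Omega(n\log^3n/d^2))$.
\end{proof}

\subsection{On the Tightness of Theorem~\ref{thm:main}}\label{sec:tight}

We first bound what an arbitrary combiner can achieve.

\begin{proposition}\label{prop:any}
Let $h:\bits^k\to\bits$ be arbitrary, let $m\ge2$, and let $k\le d\le k\sqrt m$. Then
\[
\adv_d(h\circ\AND_m)\ge\frac13\Big(\frac{d^2}{32k^3m}\Big)^k .
\]
\end{proposition}

\begin{proof}
Let $a=\lfloor d/k\rfloor$ and $Z(r)=T_a\big((m+1-2r)/(m-1)\big)$. Then $|Z|\le1$ on $[1,m]$, and $Z(0)\ge1+2a^2/m$. For a block with $r$ false variables, let $q=(Z(0)-Z(r))/(Z(0)+1)$. This polynomial has degree at most $a$. It vanishes when $\AND_m$ is true. Otherwise it lies in $[\theta,1]$, where $\theta=a^2/(m+a^2)\ge d^2/(8k^2m)$.

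For $S\subseteq[k]$, let $h_S$ be the value of $h$ when exactly the inputs in $S$ are false. Define
\[
P(x_1,\dots,x_k)=\sum_{S\subseteq[k]}h_S\prod_{i\in S}\frac{2k}{\theta}\,q(x_i),
\]
which has degree at most $d$. Let $S^*$ be the set of false blocks. Only the sets $S\subseteq S^*$ contribute. The term of $S^*$ has the correct sign and absolute value at least $1$. The other terms total at most $(1+1/(2k))^k-1<2/3$ times as much in absolute value. So $P$ has the correct sign, and $1/3\le|P|\le(4k/\theta)^k$.
\end{proof}

Take $k=2N$ and $f=\AND_m$, so that $D=\Theta(\sqrt m)$. The proposition shows that the threshold degree is at most $2N$ for every combiner. Now suppose that $\ell\le N^{1-\Omega(1)}$ and $2N\le d\le c\ell D$. Then $d/(ND)\le N^{-\Omega(1)}$, and the proposition gives advantage at least $(d/(ND))^{O(N)}$. This matches Theorem~\ref{thm:main}.

It remains to bound the gain in degree. Let $h$ be a monotone DNF of size $s\ge2$ on $k$ variables, and let $1\le\gamma\le k$. Suppose that
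\[
\tdeg(h\circ f)=\Omega(\min\{k,\ \gamma\cdot\odeg(f)\})\qquad\text{for every } f.
\]
For $f=\AND_m$ with $m=\lceil(k/\gamma)^2\rceil$, this bound is $\Omega(k)$. But $h\circ f$ is a DNF of size $s$ on $km$ variables. By the upper bound in Corollary~\ref{cor:degree}, its threshold degree is $O\big(k(\log s/\gamma)^{2/3}\big)$. Hence $\gamma=O(\log s)$. Theorem~\ref{thm:main} attains this whenever $\ell\ge\log t$.

\section{Applications}\label{sec:apps}

The degree-$d$ \emph{threshold weight} $W(F,d)$ is the least sum of the absolute values of the coefficients of an integer polynomial of degree at most $d$ that has the sign of $F$ everywhere. Klivans and Servedio asked whether every polynomial-size DNF satisfies $W(F,d)\le\exp(\tilde O(n^{1/3}))$ for some $d=\tilde O(n^{1/3})$. Bun and Thaler \cite{BT} showed that the analogous statement fails at depth three, and left the question for DNFs open. The answer is yes.

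\begin{corollary}\label{cor:weight}
Fix $A\ge1$, and let $d=\lceil Cn^{1/3}\log^{2/3}n\rceil$ for a large enough constant $C$. The maximum of $W(F,d)$ over DNFs $F$ of size at most $n^A$ on $n$ variables is $\exp(\Theta(n^{1/3}\log^{5/3}n))$.
\end{corollary}

\begin{proof}
Dividing an integer sign-representation by its weight shows that $\adv_d(F)\ge1/W(F,d)$. So the lower bound follows from Corollary~\ref{cor:error}.

For the upper bound, let $\delta=\adv_d(F)$, and let $P$ be a multilinear polynomial that attains it. Then $F(x)P(x)\ge\delta$ and $|P(x)|\le2$ for all $x$. The polynomial $P$ has at most $L=(n+1)^d$ coefficients, each of absolute value at most $2$. Round each coefficient of $(L/\delta)P$ to the nearest integer. This changes each value by at most $L/2$, so it preserves all signs. The resulting weight is at most $L(2L/\delta+1)$. By Corollary~\ref{cor:error}, this is $\exp(O(n^{1/3}\log^{5/3}n))$.
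\end{proof}

The mistake bound of the Winnow algorithm \cite{Lit} is polynomial in the weight of the target and logarithmic in the number of features. Thus Winnow, run over the parities of degree at most $d$, learns polynomial-size DNFs in time $\exp(\tilde O(n^{1/3}))$. This matches the running time that Klivans and Servedio obtained by linear programming.

\end{document}
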